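\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,times}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem*{Definitionx}{Definition}
\newtheorem{Remark}[Definition]{Remark}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem*{Theoremx}{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}
\newtheorem*{Corollaryx}{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\BK}{\mathfrak{S}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\ov}{\overline}

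\title[Automorphisms of K3 Surfaces]{Lifting Finite Order Automorphisms of K3 Surfaces in Every Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J28, 14J50, 14F30, 14G17}

\begin{document}

\begin{abstract}
We prove that every automorphism of finite order of a K3 surface in positive characteristic lifts, together with the surface, to characteristic zero. This is the analogue of Oort's conjecture for curves, and it includes wild automorphisms of supersingular surfaces in characteristic $2$. The main tool reduces the lifting of a finite group action to the lifting of a single line in crystalline cohomology, over an arbitrarily ramified base.
\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, with Witt ring $W$. Oort conjectured that a smooth projective curve over $k$ lifts to characteristic zero together with any given automorphism of finite order. Oort, Sekiguchi and Suwa \cite{OSS} proved this for orders not divisible by $p^2$. The general case is a theorem of Obus--Wewers \cite{OW} and Pop \cite{Pop}.

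By Deligne \cite{Del}, every K3 surface lifts to characteristic zero, and so the same question arises for K3 surfaces. As for curves, finite groups need not lift. The group $\mathrm{PGL}_3(\FF_4)$ acts on a K3 surface in characteristic $2$ \cite{DKo}, whereas finite groups acting on complex K3 surfaces have order at most $3840$ \cite{Kon}. Automorphisms of infinite order need not lift either, by Esnault and Oguiso \cite{EO}.

In the positive direction, Jang \cite{Jang} proved lifting theorems over $W$ for odd $p$. They apply to automorphisms that are tame, or, in finite height, that act tamely on the transcendental cohomology. For K3 surfaces of finite height over finite fields, Ito, Ito and Koshikawa \cite{IIK} lift tori of self-isogenies to rational Hodge isometries. Wild automorphisms were studied by Dolgachev and Keum \cite{DK01, DK09}. For $p>3$, Keum \cite{Keum} determined all finite orders and found only orders that also occur over $\mathbb{C}$. We know of no general lifting theorem for wild automorphisms in the literature.
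\medskip

We show that the analogue of Oort's conjecture holds without exception.

\begin{Theoremx}
Let $X$ be a K3 surface over $k$, where $p=2$ is allowed, and let $\Gamma\subseteq\Aut(X)$ be a finite cyclic group. Then there are a finite extension $\OO$ of $W$ and a smooth projective $\OO$-scheme with $\Gamma$-action whose special fiber is $X$ with the given action.
\end{Theoremx}

In particular, Keum's bound extends to characteristics $2$ and $3$.

\begin{Corollaryx}
An automorphism of finite order $n$ of a K3 surface over $k$ has the same order, and the same characteristic polynomial on $H^2$, as some automorphism of a complex projective K3 surface. In particular, $n\leq 66$.
\end{Corollaryx}

The proof has two parts. The first works for all finite groups. Put $H=H^2_\cris(X/W)$, and let $\omega\in H/pH$ be the class of a non-zero $2$-form.

\begin{Definitionx}
A line in $H\otimes_W\OO$ is \emph{admissible} for $\Gamma$ if it reduces to $k\omega$, is isotropic and $\Gamma$-stable, and is orthogonal to some $\Gamma$-invariant ample class.
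\end{Definitionx}

\begin{Theoremx}
If a finite group $\Gamma\subseteq\Aut(X)$ has an admissible line, then $(X,\Gamma)$ lifts to characteristic zero.
\end{Theoremx}

For small ramification this follows from the crystalline local Torelli theorem. Wild automorphisms require $p$-power roots of unity, and then nilpotent divided powers are no longer available. For $p=2$, they are missing already over $W$. We use Breuil--Kisin modules instead. An admissible line defines a family of $\Gamma$-lattices over $W[[u]]$ whose special member is a Frobenius twist of the generic one. A count of orbit dimensions shows that such a family becomes constant after extracting a root of $u$, see Proposition \ref{prop:constant}.

The second part produces admissible lines for cyclic groups. This is easy in finite height. For supersingular surfaces there are local configurations without admissible lines, and we exclude them using the signature of the N\'eron--Severi lattice. Characteristic $2$ is the hardest case: there, $-1$ is a wild eigenvalue whose eigenvectors need not be isotropic, and there are symplectic automorphisms of order $p^2$ over $\mathbb{C}$.
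\medskip

The sections are arranged in the following way.

Section \ref{sec:gen} collects facts on lattices, K3 crystals and symplectic automorphisms.

In Section \ref{sec:BK}, we describe deformations of K3 surfaces by Breuil--Kisin modules, for all $p$.

In Section \ref{sec:criterion}, we prove the lifting criterion.

In Section \ref{sec:split}, we study the position of $\omega$ relative to the invariant lattices of a supersingular surface.

In Section \ref{sec:cyclic}, we construct admissible lines and prove the main theorem.

\section{Generalities on Lattices and K3 Surfaces}
\label{sec:gen}

We write $K=W[1/p]$, and $\sigma$ for the Frobenius of $W$. A \emph{finite extension} of $W$ is the ring of integers in a finite extension of $K$. For a $W$-module $M$, we put $\ov M=M/pM$.

\subsection{Lattices}
A \emph{lattice} over a ring is a finite free module with a quadratic form $q$, and we put $(x,y)=q(x+y)-q(x)-q(y)$. Thus $(x,x)=2q(x)$, and lattices over $\ZZ$ are even. A lattice is \emph{self-dual} if $(\ ,\ )$ is perfect. We write $M^\vee$ for the dual of $M$, and $M(a)$ for $M$ with the form $aq$. A \emph{line} is a direct summand of rank one. It is \emph{isotropic} if $q$ vanishes on it. If a group $\Delta$ acts on $M$, then $M^\Delta$ denotes the invariants and $M_\Delta$ their orthogonal complement.

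Let $\Lambda$ be the $\ZZ_p$-lattice with basis $e_0,\dots,e_{21}$ and $q=\sum_{i=0}^{10}x_ix_{21-i}$. Its orthogonal group $G$ is smooth over $\ZZ_p$, also for $p=2$. Let $A$ be a complete Noetherian local $W$-algebra with residue field $k$, and let $E$ be a non-zero divisor in its maximal ideal. Let $M$ be a self-dual $A$-lattice of rank $22$, and let $\ell\subset M/EM$ be an isotropic line. By Witt's theorem and smoothness, we can identify $M$ with $\Lambda\otimes A$ so that $e_0$ spans $\ell$. We define the self-dual lattice
\[
 M[\ell]\,:=\,\langle E^{-1}e_0,\,e_1,\dots,e_{20},\,Ee_{21}\rangle\,\subset\,M[1/E].
\]

\begin{Lemma}
The lattice $M[\ell]$ depends only on $\ell$.
\end{Lemma}

\begin{proof}
Let $g=(g_{ij})\in G(A)$ preserve the line spanned by $e_0$ modulo $E$. Then $g_{00}$ is a unit, and $E$ divides $g_{i0}$ for $i>0$. From $q(ge_0)=0$ we get $E^2\mid g_{21,0}$. From $(ge_j,ge_0)=0$ we get $E\mid g_{21,j}$ for $1\leq j\leq20$. Hence $g$ preserves $M[\ell]$.
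\end{proof}

\subsection{K3 crystals}
\label{subsec:crystals}
Let $X$ be a K3 surface over $k$. The module $H=H^2_\cris(X/W)$ is free of rank $22$, with perfect cup product and $\sigma$-linear Frobenius $\Phi$. We have $\ov H=H^2_\dR(X/k)$, with $\Fil^2=k\omega$ and $\Fil^1=\omega^\perp$, and $\Phi$ is non-zero on $\ov H$. Chern classes $c$ satisfy $\Phi c=pc$ and $\ov c\in\Fil^1$. The universal formal deformation of $X$ lives over $W[[t_1,\dots,t_{20}]]$, deformations have no infinitesimal automorphisms, and $X$ has a projective lift \cite{Del}. There are two cases, see \cite[Section II.7.2]{Ill} and \cite{NO}.

\begin{enumerate}
\item[(a)] If $X$ has finite height, then $H=H_{<1}\oplus H_1\oplus H_{>1}$ according to slopes. The isocrystal $H_{>1}\otimes K$ is simple, $\Phi$ is divisible by $p$ on $H_1\oplus H_{>1}$, and $H_{>1}=(H_1\oplus H_{>1})^\perp$.
\item[(b)] If $X$ is supersingular, that is, of infinite height, then $N=\mathrm{NS}(X)$ has signature $(1,21)$, by \cite{Art} and the Tate conjecture \cite{Mau, Cha, MP, KM, IIK}. It is self-dual at all primes other than $p$, and
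\[
 N\otimes\ZZ_p=\{x\in H\,|\,\Phi x=px\},\qquad pN^\vee\subseteq N,
\]
see \cite{Art}, \cite[Section II.7.2]{Ill} and \cite[Chapter 17]{Huy}.
\end{enumerate}

\subsection{Symplectic automorphisms}
\label{subsec:table}
By Nikulin \cite{Nik1}, a non-trivial symplectic automorphism of finite order $n$ of a complex K3 surface has $n\leq8$, and its action on $H^2(\ZZ)$ depends only on $n$. The invariant lattice $T_n$ has the following rank and discriminant group \cite{GS}, where $m^a$ stands for $(\ZZ/m\ZZ)^a$.
\[
\begin{array}{c|ccccccc}
 n&2&3&4&5&6&7&8\\ \hline
 \rk T_n&14&10&8&6&6&4&4\\
 T_n^\vee/T_n&2^8&3^6&2^2\,4^4&5^4&6^4&7^3&2^1\,4^1\,8^2
\end{array}
\]
With $\UU$ the hyperbolic plane, we also have \cite{GS}
\begin{equation}
\label{eq:T}
 T_4\cong\UU\oplus\UU(4)^2\oplus\langle-2\rangle^2,\qquad
 T_n\cong\UU\oplus\UU(n)^2\quad(n=5,6).
\end{equation}
In characteristic $p$, a symplectic automorphism of order $n>1$ prime to $p$ has $n\leq8$ and the same number of fixed points as over $\mathbb{C}$ \cite[Theorem 3.3]{DK09}. By the Lefschetz formula, the rank of its invariants in $H^2$ is again given by the table.

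\section{Breuil--Kisin Modules and Deformations}
\label{sec:BK}

In this section, we classify the formal deformations of $X$ over a finite extension $\OO$ of $W$. For $p\geq3$, there is such a classification in terms of displays, due to Langer--Zink \cite{LZ} and Lau \cite{Lau}. The linear algebra below is a special case of the deformation theory of prismatic $G$-displays \cite{Ito}. Since we need the application to K3 surfaces for $p=2$, we give a direct proof.

\subsection{K3 modules}
Let $\pi$ be a uniformizer of $\OO$. Put $\BK=W[[u]]$, with Frobenius $\varphi$ given by $u\mapsto u^p$. Let $E$ generate the kernel of $\BK\to\OO$, $u\mapsto\pi$, normalized by $E(0)=p$. For $1\leq n\leq\infty$, put $\BK_n=\BK/u^n$ and $\OO_n=\BK_n/E$, where $\BK_\infty=\BK$.

\begin{Definition}
A \emph{K3 module} over $\BK_n$ consists of a self-dual $\BK_n$-lattice $M$ of rank $22$, an isotropic line $\ell\subset\varphi^*M/E$, and an isometry
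\[
 \Psi\,:\,(\varphi^*M)[\ell]\,\stackrel{\sim}{\longrightarrow}\,M .
\]
\end{Definition}

Let $\XX$ be a formal deformation of $X$ over $\OO_n$. Let $M(\XX)$ be its second prismatic cohomology group relative to the prism $(\BK_n,(E))$. We use the following properties, see \cite[Theorem 1.8]{BS}. Prismatic cohomology is a perfect complex with cup product, and it commutes with base change of prisms. Its Frobenius pull-back computes de Rham cohomology modulo $E$, and crystalline cohomology if $E=p$. Since $H^*_\dR(X/k)$ lives in even degrees, all cohomology groups are free and commute with base change. There is a Frobenius $F:\varphi^*M(\XX)\to M(\XX)$, which is bijective after inverting $E$. Finally, the comparison of the Nygaard and Hodge filtrations \cite[Section 5.2]{BL} shows that $F$ modulo $E$ factors through the projection
\begin{equation}
\label{eq:nygaard}
 \varphi^*M(\XX)/E\,=\,H^2_\dR(\XX/\OO_n)\,\longrightarrow\,H^2(\XX,\OO_\XX).
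\end{equation}

\begin{Proposition}
\label{prop:module}
With the cup product, the line $\ell(\XX)=\Fil^2H^2_\dR(\XX/\OO_n)$ and $\Psi=F/E$, the module $M(\XX)$ is a K3 module.
\end{Proposition}

\begin{proof}
Deformations of $X$ are unobstructed, so we may assume $n=\infty$. The fourth cohomology group is free of rank one. Choose a generator that lifts the fundamental class of $X$. On it, $F$ is multiplication by a unit of $\BK[1/E]$ with constant term $p^2$, that is, by $vE^2$ with $v(0)=1$. After multiplying the generator by $\prod_{i\geq0}\varphi^i(v)$, we have $v=1$. This determines the generator, also modulo each power of $u$. The cup product thus becomes a perfect $\BK$-valued form on $M=M(\XX)$, with $(Fx,Fy)=E^2(x,y)$.

We claim that $(x,x)\in2\BK$ for all $x\in M$. We may assume $p=2$. Let $C$ be a completed algebraic closure of $\OO[1/p]$, with tilt $C^\flat$. By \cite[Example 1.9]{BS} and \cite[Theorem 14.3]{BMS}, prismatic cohomology becomes $H^*_{\text{\'et}}(\XX_C,\ZZ_2)\otimes W(C^\flat)$ after extension of scalars to $W(C^\flat)$, compatibly with cup products. As $\BK/2\to C^\flat$ is injective, it suffices to show that all squares vanish in degree two \'etale cohomology of $\XX_C$ with coefficients in $\FF_2$. This holds if $\XX$ is projective, because the K3 lattice is even. Now, the universal deformation gives a smooth and proper family over the open unit polydisc, which is connected. The $\FF_2$-cohomology of such a family is locally constant \cite[Theorem 10.5.1]{SW}, and some fiber is projective. This proves the claim, so $M$ is a self-dual lattice.

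Identify $\varphi^*M$ with $\Lambda\otimes\BK$ so that $e_0$ spans $\ell(\XX)$. By \eqref{eq:nygaard}, we have $Fe_j\in EM$ for $j\leq20$. The vectors $Fe_j/E$ with $1\leq j\leq20$ span a self-dual sublattice. Its orthogonal complement is a self-dual plane, which contains the isotropic vectors $Fe_0/E$ and $Fe_{21}$. Their product is $E$. Since $\Phi$ is non-zero on $\ov H$, the vector $Fe_{21}$ is primitive, so it is part of a hyperbolic basis $e',Fe_{21}$ of this plane. It follows that $Fe_0/E=Ee'$. Hence $F/E$ maps the given basis of $(\varphi^*M)[\ell]$ to a basis of $M$.
\end{proof}

For $n=1$, we have $\varphi^*M(X)=H$. Thus $H$ is a self-dual lattice, also for $p=2$. We put $H':=H[k\omega]$. Then
\begin{equation}
\label{eq:Hprime}
 p^{-1}\Phi\,:\,H'\,\longrightarrow\,H
\end{equation}
is a bijective $\sigma$-linear isometry. It commutes with $\Aut(X)$ and fixes Chern classes. By definition of $H'$,
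\begin{equation}
\label{eq:cap}
 H\cap H'\,=\,\{x\in H\,|\,(\ov x,\omega)=0\},
\end{equation}
and if $x\in H'\setminus H$, then $px\in H$ reduces to a non-zero multiple of $\omega$.

\subsection{Classification of deformations}
A \emph{deformation} of $M(X)$ over $\BK_n$ is a K3 module together with an identification of its reduction modulo $u$ with $M(X)$.

\begin{Theorem}
\label{thm:ST}
The assignment $\XX\mapsto M(\XX)$ is an $\Aut(X)$-equivariant bijection between isomorphism classes of formal deformations of $X$ over $\OO$ and of deformations of $M(X)$ over $\BK$.
\end{Theorem}

\begin{proof}
Equivariance follows from functoriality. The Frobenius of $\BK_{n+1}$ factors through $\BK_n$. So for a K3 module $(M_n,\ell_n,\Psi_n)$ over $\BK_n$, all lifts $M_{n+1}$ have the same Frobenius pull-back $D=M_n\otimes_\varphi\BK_{n+1}$. If $\ell$ is the line of such a lift, then $\Psi$ identifies $M_{n+1}$ with $D[\ell]$. Conversely, every isotropic line $\ell\subset D/E$ that lifts $\ell_n$ defines a lift $D[\ell]$. Hence deformations of K3 modules have no automorphisms, and the lifts of $M_n$ form a torsor under $\mathrm{Hom}(\Fil^2,\Fil^1/\Fil^2)$.

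The lifts of a deformation $\XX_n$ over $\OO_n$ to $\OO_{n+1}$ form a torsor under $H^1(X,\Theta_X)$. By induction on $n$, it suffices to show that the map between the two torsors is equivariant, up to sign, for the cup product isomorphism
\begin{equation}
\label{eq:KS}
 H^1(X,\Theta_X)\,\cong\,\mathrm{Hom}(\Fil^2,\Fil^1/\Fil^2).
\end{equation}

Let $\XX$ and $\XX'$ be lifts of $\XX_n$ that differ by $a\in H^1(X,\Theta_X)$. Consider the prism $A=\BK_{n+1}\times_{\BK_n}\BK_{n+1}$. The two lifts glue to a deformation $\YY$ over $A/E=\OO_{n+1}\times_{\OO_n}\OO_{n+1}$. Let $W[\epsilon]$ be the dual numbers, with $\varphi(\epsilon)=0$. The map
\[
 A\,\longrightarrow\,W[\epsilon],\qquad (x,\,x+bu^n)\,\longmapsto\,x(0)+b\epsilon\qquad(b\in W)
\]
commutes with $\varphi$ and sends $E$ to $p$. The base change $Y$ of $\YY$ to $k[\epsilon]$ is the first order deformation with class $a$. The Frobenius of $A$ factors through $\BK_n$, so $\varphi^*M(\YY)=M(\XX_n)\otimes_\varphi A$. The Hodge line of $\YY$ specializes to those of $\XX$, $\XX'$ and $Y$. Hence $\ell(\XX')-\ell(\XX)$ equals the difference between the Hodge line of $Y$ and the constant line, taken in the induced trivialization
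\[
 H^2_\cris(Y/W[\epsilon])\,=\,\varphi^*M(Y)\,=\,H\otimes W[\epsilon].
\]
This trivialization commutes with Frobenius and is the identity modulo $\epsilon$. There is only one such trivialization, because $\varphi(\epsilon)=0$ and $\Phi$ is bijective on $H\otimes K$. It is therefore the one given by the crystalline connection. With respect to the latter, the Hodge line moves by the image of $a$ under \eqref{eq:KS}.
\end{proof}

\section{The Lifting Criterion}
\label{sec:criterion}

Let $\Gamma$ be a finite group. A \emph{marked lattice} is a self-dual lattice of rank $22$ together with an action of $\Gamma$ by isometries and a $\Gamma$-invariant vector. We keep the notation $\BK$ and $E$. Replacing $u$ by a $p$-power root of itself amounts to replacing $\OO$ by a finite extension.

\begin{Proposition}
\label{prop:constant}
Let $H$ be a marked $W$-lattice whose vector $c$ satisfies $q(c)\neq0$. Let $M$ be a marked $\BK$-lattice, and put $M_0=M/uM$. Suppose that there are isomorphisms of marked lattices
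\[
 M[1/E]\,\cong\,H\otimes\BK[1/E]\qquad\text{and}\qquad \sigma^*M_0\,\cong\,H .
\]
Then, after replacing $u$ by a $p$-power root, there is an isomorphism of marked lattices $M\cong M_0\otimes\BK$ that is the identity modulo $u$.
\end{Proposition}

\begin{proof}
We identify all underlying lattices with base changes of $\Lambda$. A marking is then a point of the affine space $\mathbb{A}=\mathrm{End}(\Lambda)^\Gamma\times\Lambda$, where the exponent denotes a product of $|\Gamma|$ copies. The group $G$ acts on $\mathbb{A}$. Let $\xi\in\mathbb{A}(\BK)$ and $\xi_0,\eta\in\mathbb{A}(W)$ be the markings of $M$, $M_0$ and $H$.

We first work modulo $p^r$, for a fixed $r$. The Greenberg transform gives a smooth algebraic group $G_r$ acting on an affine space $\mathbb{A}_r$, both defined over $\FF_p$. Their points in a perfect ring $R$ are $G(W_r(R))$ and $\mathbb{A}(W_r(R))$. Take $R=\bigcup_mk[[u^{1/p^m}]]$. This is a perfect Henselian valuation ring with residue field $k$, and
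\[
 W_r(R)\,=\,\bigcup_m W[[u^{1/p^m}]]/p^r .
\]
Thus $\xi$ defines an $R$-point of $\mathbb{A}_r$. Let $Z\subseteq\mathbb{A}_r\otimes k$ be the orbit of $\eta$. Since $E$ is invertible in $W_r(\mathrm{Frac}\,R)$, the generic point of $\mathrm{Spec}\,R$ maps to $Z$. So $\xi_0$ lies in the closure of $Z$. We also have $\sigma(\xi_0)\in Z$, so the orbit of $\xi_0$ has the same dimension as $Z$. The boundary of $Z$ has smaller dimension. Hence $\xi_0\in Z$, and $\xi$ is an $R$-point of $Z$.

The orbit map $G_r\otimes k\to Z$ of $\xi_0$ is the composition of a smooth surjection, namely the quotient by the reduced stabilizer, with a universal homeomorphism. As $R$ is perfect and strictly Henselian, $\xi$ lifts along both maps. So $\xi\equiv g\xi_0$ modulo $p^r$ for some $g\in G(W_r(R))$. After replacing $u$ by a root, $g$ is defined over $\BK/p^r$, and it lifts to $G(\BK)$ by smoothness. We may thus assume $\xi\equiv\xi_0$ modulo $p^r$.

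For large $r$, we remove the remaining error by averaging, as in Maranda's theorem \cite{Mar}. Write $\xi=(\rho,c')$ and $\xi_0=(\rho_0,c_0)$. The operator
\[
 a\,=\,\frac{1}{|\Gamma|}\sum_{g\in\Gamma}\rho_0(g)\rho(g)^{-1}
\]
is $p$-adically close to $1$ and intertwines $\rho$ with $\rho_0$. The same holds for the isometry $a(a^*a)^{-1/2}$, where $a^*$ is the adjoint and the root is given by the binomial series. So we may assume $\rho=\rho_0$, with $c'$ still close to $c_0$. We have $q(c')=q(c)=q(c_0)\neq0$. Let $s_v$ denote the reflection in $v$, defined over $\BK[1/p]$. Then $s_{c_0}s_{c_0+c'}$ commutes with $\Gamma$ and maps $c'$ to $c_0$. It is close to $s_{c_0}s_{2c_0}=1$, and hence integral. This gives an isomorphism $M\cong M_0\otimes\BK$. We compose it with the inverse of its reduction modulo $u$.
\end{proof}

\begin{Theorem}
\label{thm:criterion}
Let $X$ be a K3 surface over $k$, and let $\Gamma\subseteq\Aut(X)$ be finite. If there is an admissible line $\ell\subset H\otimes\OO$, then $(X,\Gamma)$ has a projective lift over a finite extension of $\OO$.
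\end{Theorem}

\begin{proof}
Let $\mathcal{L}$ be an ample line bundle whose class $c\in H$ is $\Gamma$-invariant and orthogonal to $\ell$. The lattice $(H\otimes\BK)[\ell]$ is $\Gamma$-stable and contains $c\otimes1$. Its reduction modulo $u$ is $H'$. By \eqref{eq:Hprime}, Proposition \ref{prop:constant} applies. After enlarging $\OO$, we get a $\Gamma$-equivariant isometry
\[
 \kappa\,:\,(H\otimes\BK)[\ell]\,\longrightarrow\,H'\otimes\BK
\]
that fixes $c\otimes1$ and is the identity modulo $u$. Let $\Psi_0:H'\to M(X)$ be the structure map of $M(X)$. The Frobenius pull-back of $M(X)\otimes\BK$ is $H\otimes\BK$. Therefore
\[
 \big(M(X)\otimes\BK,\ \ell,\ (\Psi_0\otimes1)\circ\kappa\big)
\]
is a deformation of $M(X)$, to which the $\Gamma$-action extends. By Theorem \ref{thm:ST}, it comes from a formal deformation $\XX$ over $\OO$ whose class is fixed by $\Gamma$. So every element of $\Gamma$ extends to $\XX$. These extensions are unique, and hence define an action.

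It remains to lift a power of $\mathcal{L}$. Some power $\mathcal{L}^{p^m}$ extends to the infinitesimal thickening $\XX\otimes\OO/p$. Let $\mathcal{S}\subset K[[u]]$ be the $p$-completed divided power envelope of $E$ in $\BK$. By the crystalline comparison \cite[Theorem 5.2]{BS},
\[
 H^2_\cris\big((\XX\otimes\OO/p)/\mathcal{S}\big)\,=\,\varphi^*M(\XX)\otimes\mathcal{S}\,=\,H\otimes\mathcal{S}.
\]
By construction, Frobenius multiplies $c\otimes1$ by $\varphi(E)$. Hence it multiplies $c\otimes\lambda$ by $p$, where $\lambda=\prod_{i\geq1}(\varphi^i(E)/p)\in\mathcal{S}$. A vector on which Frobenius acts by $p$ is determined by its value at $u=0$, as one sees from its lowest order term. So the Chern class of the extension of $\mathcal{L}^{p^m}$ is $p^mc\otimes\lambda$. Its image in $H^2_\dR(\XX/\OO)$ lies in $\ell^\perp=\Fil^1$. By Berthelot and Ogus \cite[Theorem 3.8]{BO}, this implies that a power of $\mathcal{L}$ lifts to $\XX$. Grothendieck's existence theorem now algebraizes $\XX$ and the action.
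\end{proof}

\section{Split Subgroups on Supersingular Surfaces}
\label{sec:split}

In this section, $X$ is supersingular and $N=\mathrm{NS}(X)$, so $H\otimes K=N\otimes K$. We let $\Gamma$ be the image in $\mathrm{O}(N)$ of a finite cyclic subgroup of $\Aut(X)$. We write $\Gamma=\Gamma_p\times\Gamma'$, where $\Gamma_p$ is the Sylow $p$-subgroup.

\subsection{The position of the 2-form}
For a non-degenerate subspace $V\subseteq N\otimes\QQ$, put $H(V)=H\cap(V\otimes K)$. Since $H$ is self-dual, $\ov{H(V)}$ and $\ov{H(V^\perp)}$ are the orthogonal complements of each other in $\ov H$.

\begin{Lemma}
\label{lem:dichotomy}
The class $\omega$ lies in $\ov{H(V)}$ or in $\ov{H(V^\perp)}$. If it lies in $\ov{H(V^\perp)}$, then $H(V)=(N\cap V)\otimes W$.
\end{Lemma}

\begin{proof}
Put $H'(V)=H'\cap(V\otimes K)$. The map \eqref{eq:Hprime} sends $H'(V)$ onto $H(V)$, so the discriminants of these lattices have the same valuation. In particular, they are equal as soon as one contains the other.

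If $\omega\notin\ov{H(V)}$, then $H'(V)\subseteq H(V)$, by the remark after \eqref{eq:cap}. Equality follows, and then $\omega$ is orthogonal to $\ov{H(V)}$ by \eqref{eq:cap}. This proves the first assertion. If $\omega$ is orthogonal to $\ov{H(V)}$, then $H(V)\subseteq H'(V)$, and again equality holds. So $p^{-1}\Phi$ is bijective on $H(V)$. Since $k$ is algebraically closed, $H(V)$ is spanned by fixed vectors, and these lie in $N\otimes\ZZ_p$.
\end{proof}

\begin{Definition}
A subgroup $\Delta\subseteq\Gamma$ is \emph{split} if $\omega\notin\ov{H_\Delta}$.
\end{Definition}

The trivial group is split, and so is every subgroup of a split group. Let $\Delta$ be split. By Lemma \ref{lem:dichotomy}, $\omega$ lies in $\ov{H^\Delta}$. It does not lie in the radical of the bilinear form on this space. So by Hensel's lemma, it lifts to an isotropic vector $e\in H^\Delta$, which is part of a hyperbolic pair $e,f$. We obtain
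\begin{equation}
\label{eq:split}
 H^\Delta\,=\,\langle e,f\rangle\perp P_0,\qquad \ov e=\omega,\qquad H_\Delta\,=\,N_\Delta\otimes W .
\end{equation}

\subsection{Projective summands}
The next lemma moves $\omega$ into a smaller self-dual lattice.

\begin{Lemma}
\label{lem:projective}
Let a finite cyclic group $\Gamma$ act on a self-dual $W$-lattice $U$, and let $\tau\in\Gamma$ have order $p$. Suppose that $L=U_{\langle\tau\rangle}$ satisfies $L=(1-\tau)L^\vee$. Let $\omega\in\ov U\setminus\ov L$ span a $\Gamma$-stable line. Then there is a $\Gamma$-stable decomposition $U=Q\perp U_1$ such that
\begin{enumerate}
\item $Q$ is a projective $W[\Gamma]$-module with $(1-\tau)Q=L$, and
\item $\tau$ acts trivially on $U_1$, and $\omega\in\ov{U_1}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $U_\omega=\{x\in U\,|\,(\ov x,\omega)=0\}$. As $\omega\notin\ov L$, some $\tau$-invariant vector lies outside $U_\omega$. Hence the orthogonal projection $\mathrm{pr}:U_\omega\to L^\vee$ is surjective. Put $\nu=1+\tau+\dots+\tau^{p-1}$. Each local factor of $W[\Gamma]$ becomes a discrete valuation ring modulo $\nu$, and $\nu$ kills the torsion-free module $L^\vee$. So $L^\vee\cong Q/\nu Q$ for a projective $W[\Gamma]$-module $Q$. We lift $Q\to L^\vee$ to a map $Q\to U_\omega$ and pull back the form to $Q$.

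We claim that $Q$ is self-dual. Otherwise, the radical of $\ov Q$ contains a non-zero $\tau$-invariant vector. As $\ov Q$ is free over $k[\langle\tau\rangle]$, this vector equals $(1-\tau)^{p-1}\ov x$ for some $x\in Q$. Then $(1-\tau)^{p-1}\mathrm{pr}(x)$ pairs with $L^\vee$ into $pW$. So it lies in $pL=(1-\tau)^pL^\vee$. This gives $\mathrm{pr}(x)\in(1-\tau)L^\vee$, and hence $x\in(1-\tau)Q+\nu Q$. But then $(1-\tau)^{p-1}\ov x=0$, a contradiction.

Thus $Q$ embeds as an orthogonal summand, and we put $U_1=Q^\perp$. We have $(1-\tau)Q=(1-\tau)L^\vee=L$. So $U_1$ is orthogonal to $L$, which means that $\tau$ fixes it. Finally, $Q\subseteq U_\omega$ gives $\omega\in\ov{U_1}$.
\end{proof}

\subsection{Classification of split subgroups}

\begin{Proposition}
\label{prop:nikulin}
Let $\Delta$ be split of order $n>1$, with generator $g$. Then $n\leq8$, and $N_\Delta$ is $\Delta$-equivariantly isometric to the orthogonal complement of $T_n$ in the K3 lattice. If $n$ is a power of $p$, then $n\leq5$ and
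\begin{equation}
\label{eq:tight}
 H_\Delta\,=\,(1-g)H_\Delta^\vee .
\end{equation}
\end{Proposition}

\begin{proof}
Put $L=N_\Delta$, $S=N^\Delta$ and $s=\rk S$. By \eqref{eq:split}, we have $s\geq2$. We first assume $s\geq3$.

The lattice $S$ contains an ample class. So $L$ is negative definite, and by Riemann--Roch it contains no vector of square $-2$. At primes other than $p$, the discriminant forms of $L$ and $S$ are opposite. By \eqref{eq:split}, the discriminant forms of $L\otimes W$ and $P_0$ are opposite. Hence $\Delta$ acts trivially on $L^\vee/L$, and the $p$-part of this group needs at most $s-2$ generators. Also, $S\otimes W$ has finite colength in $H^\Delta$, so $|\det S|/|\det L|$ is an even power of $p$.

We claim that there is an even lattice $T$ of signature $(t_+,t_-)=(3,s-3)$ whose discriminant form is opposite to that of $L$. We check the conditions of \cite[Theorem 1.10.1]{Nik2}. The signature condition is $6-s\equiv22-s$ modulo $8$. The discriminant group needs at most $s$ generators. The remaining conditions concern primes at which it needs exactly $s$ generators. At such a prime, they involve only the local discriminant form and the class of $(-1)^{t_-}|\det L|$ modulo squares of local units. These primes differ from $p$, so the conditions hold because they hold for $S$, which has $t_-=s-1$. This proves the claim.

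Gluing $T$ and $L$ gives the K3 lattice, and $\Delta$ acts on it with invariant lattice $T$. The orthogonal complement of a very general positive $3$-plane in $T\otimes\mathbb{R}$ meets the K3 lattice in $L$, and so contains no vector of square $-2$. By the surjectivity of the period map and the Torelli theorem, $\Delta$ is induced by a symplectic automorphism of a complex K3 surface, as in \cite[Section 4]{Nik1}. Hence $n\leq8$ and $T\cong T_n$.

If $n$ is a power of $p$, then the bound $s-2$ on the number of generators excludes $n=7$ and $n=8$. For $n=2,3,4,5$, the ranks in the table determine the eigenvalues of $g$. They show that $\det(1-g\,|\,L)$ equals $2^8,3^6,2^{10},5^4$, respectively, which is the order of $L^\vee/L$. As $(1-g)L^\vee\subseteq L$, we get \eqref{eq:tight}.

It remains to exclude $s=2$, which we do by induction on $n$. If $s=2$, then $H^\Delta$ and $H_\Delta$ are self-dual. There are four cases.
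\begin{enumerate}
\item[-] If $p\nmid n$, then $\Delta$ is a tame symplectic group. So $s\geq4$ by Section \ref{subsec:table}.
\item[-] If $n=p$, then $L$ is even, unimodular and definite of rank $20$, which is impossible.
\item[-] If $n$ is a higher power of $p$, then \eqref{eq:tight} holds for the subgroup of order $p$. By Lemma \ref{lem:projective}, $H$ has a non-zero orthogonal summand $Q$ that is free over $W[\Delta]$. The form on $Q^\Delta$ is divisible by $p$, so $H^\Delta$ is not self-dual.
\item[-] Otherwise, $\Delta=\Delta_p\times\Delta'$ with both factors non-trivial, and \eqref{eq:tight} holds for $\Delta_p$ and its generator $g_p$. The lattice $Y=(H_{\Delta_p})^{\Delta'}$ is an orthogonal summand of both $H_{\Delta_p}$ and $H_\Delta$. Hence $Y=(1-g_p)Y^\vee=(1-g_p)Y$, and $Y=0$ by Nakayama's lemma. Then $H^\Delta=H^{\Delta'}$, which has rank at least $4$.\qedhere
\end{enumerate}
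\end{proof}

\begin{Corollary}
\label{cor:U}
Let $\Delta\subseteq\Gamma_p$ be split. Then there is a $\Gamma$-stable self-dual sublattice $U\subseteq H^\Delta$ with $\omega\in\ov U$. For $p=2$, it can be chosen so that
\begin{enumerate}
\item $\rk U^{\Gamma'}\equiv\rk H^{\Gamma'}$ modulo $4$ if $|\Delta|\leq2$, and
\item $\rk U=2$ if $|\Delta|=4$.
\end{enumerate}
\end{Corollary}

\begin{proof}
By Proposition \ref{prop:nikulin}, the order of $\Delta$ is $1$, $p$ or $4$. If it is $1$, we take $U=H$.

If it is $p$, then Lemma \ref{lem:projective} gives $H=Q\perp U_1$, and we take $U=U_1$. For $p=2$, the rank of $Q^{\Gamma'}$ is twice the rank of $(N_\Delta)^{\Gamma'}$. The latter is even, because $N_\Delta$ has rank $8$ and $\Gamma'$ has odd order.

If it is $4$, we first apply the lemma to the involution $\tau\in\Delta$. Then $Q$ is free of rank $4$ over $W[\Delta]$, and $U_1$ has rank $6$. The lattice $Q^\Delta$ has rank $4$ and discriminant $4^4$, whereas $H^\Delta$ has rank $8$ and discriminant $2^{10}$. So $L_1=(U_1)_\Delta$ has rank $2$ and discriminant $2^2$. Since $\Delta$ acts on $U_1$ through an involution, we have $2L_1^\vee\subseteq L_1$, and equality follows. We can thus apply the lemma again, to the action of $\Gamma/\langle\tau\rangle$ on $U_1$. This leaves a lattice $U$ of rank $2$.
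\end{proof}

\section{Lifting of Cyclic Actions}
\label{sec:cyclic}

\subsection{Eigenvectors and isotropic vectors}
We need two elementary lemmas.

\begin{Lemma}
\label{lem:eigen}
Let a finite cyclic group $\Gamma=\Gamma_p\times\Gamma'$ act on a finite free $W$-module $M$. Suppose that all eigenvalues of a generator of $\Gamma_p$ have the same order $m$. Then every $\Gamma$-stable line in $\ov M$ lifts to a $\Gamma$-stable line in $M\otimes W[\zeta_m]$.
\end{Lemma}

\begin{proof}
We may assume that $\Gamma'$ acts by a character. Let $f$ be the $m$-th cyclotomic polynomial, of degree $d$. Then $M$ is free over the discrete valuation ring $W[x]/(f)$, and $f\equiv(x-1)^d$ modulo $p$. The given line is killed by $x-1$, so it is spanned by $(x-1)^{d-1}\ov y$ for some $y\in M$. This vector lifts to the eigenvector $\frac{f(x)}{x-\zeta_m}\,y$.
\end{proof}

\begin{Lemma}
\label{lem:isotropic}
Let $M$ be a $W$-lattice such that $q$ is not identically zero on $\ov M$. Then every isotropic line in $\ov M$ lifts to an isotropic line over a finite extension of $W$.
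\end{Lemma}

\begin{proof}
Let $v\in M$ lift a generator of the line, and choose $w\in M$ such that $q(w)$ is a unit. The polynomial $q(v+zw)$ has unit leading coefficient, and its constant term is divisible by $p$. So it has a root $z$ of positive valuation.
\end{proof}

\subsection{Invariant lines}
We return to the setting of Section \ref{sec:split} and put $P=H^\Gamma$. By the radical of $\ov P$ we mean the radical of its bilinear form.

\begin{Lemma}
\label{lem:invariant}
Suppose that $\omega\in\ov P$. Suppose also that there is a class $c\in N^\Gamma$ such that $\ov c$ is not in the radical of $\ov P$, and such that $q$ is not identically zero on $\ov c^\perp\subset\ov P$. Then $\Gamma$ has an admissible line.
\end{Lemma}

\begin{proof}
After adding a large multiple of $p$ times an invariant ample class, $c$ is ample. The map $(c,-):P\to W$ is surjective. So its kernel is a direct summand with reduction $\ov c^\perp$, which contains $\omega$. We apply Lemma \ref{lem:isotropic} to this kernel.
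\end{proof}

\begin{Proposition}
\label{prop:splitcase}
If $\Gamma$ is split, then it has an admissible line.
\end{Proposition}

\begin{proof}
Write $P=\langle e,f\rangle\perp P_0$ as in \eqref{eq:split}, and put $S=N^\Gamma$. Both $H$ and $H'$ lie between $N\otimes W$ and its dual. So $pH$ and $pH'$ are contained in $N\otimes W$. Since $e/p\in H'$, we get $e\in S\otimes W$. Hence there is a class $c\in S$ that does not reduce into the radical of $\ov P$. As $\ov c$ is orthogonal to $\omega$, we have $\ov c=\alpha\ov e+c_0$ with $\alpha\in k$ and $c_0\in\ov{P_0}$.

Suppose that $q(y)\neq0$ for some $y\in\ov{P_0}$. If $\alpha\neq0$, then $q$ is non-zero on the vector $y-\alpha^{-1}(y,c_0)\ov f$ of $\ov c^\perp$. If $\alpha=0$, then it is non-zero on the vector $\ov e+\ov f$ of $\ov c^\perp$. In both cases, Lemma \ref{lem:invariant} applies.

It remains to show that $q$ cannot vanish identically on $\ov{P_0}$. Suppose that it does. Then the $p$-part of the discriminant group of $N_\Gamma$ needs exactly $\rk S-2$ generators. Put $n=|\Gamma|$. By Proposition \ref{prop:nikulin} and the table, $n$ is $4$, $5$ or $6$, and $p$ divides $n$. Moreover, $P_0$ has the discriminant form of $T_n\otimes W$.

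If $n=4$, then by \eqref{eq:T} there is an $x\in P_0^\vee$ with $2x\in P_0$ and $(x,x)\notin W$. This contradicts $(x,x)=q(2x)/2\in W$.

Let $n$ be $5$ or $6$. Then $pP_0^\vee=P_0$ and $pH_\Gamma^\vee\subseteq H_\Gamma$. Every $x\in P^\vee$ is the projection of a vector $x+x'\in H$ with $x'\in H_\Gamma^\vee$. Both $p(x+x')$ and $px'$ lie in $N\otimes W$, the latter by \eqref{eq:split}. So $pP^\vee\subseteq S\otimes W$. Together with $e\in S\otimes W$ and $S\subset H\cap H'$, this gives
\[
 S\otimes W\,=\,\langle e,pf\rangle\perp P_0 .
\]
Hence $S(1/p)$ is an even lattice that is self-dual at $p$. At the other primes, $S$ has the discriminant form of $T_n$. By \eqref{eq:T}, this form has an isotropic subgroup equal to its own orthogonal complement, and scaling by the unit $1/p$ preserves this property. So $S(1/p)$ has an even unimodular overlattice. Its signature is $(1,5)$, which is impossible because $1-5$ is not divisible by $8$.
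\end{proof}

\subsection{The eigenvalue $-1$ in characteristic 2}
The following situation has no counterpart for odd $p$.

\begin{Proposition}
\label{prop:two}
Let $p=2$. Suppose that $\Gamma'$ fixes $\omega$, and that the largest split subgroup $\Delta$ of $\Gamma_2$ has index $2$. Then $\Gamma$ has an admissible line.
\end{Proposition}

\begin{proof}
Let $U$ be as in Corollary \ref{cor:U}. The lattice $Y=U^{\Gamma'}$ is self-dual, and $\Gamma$ acts on it through an involution $g$. Let $Y_+$ and $Y_-$ be its eigenlattices. They satisfy $2Y_\pm^\vee\subseteq Y_\pm$. Since $\Gamma_2$ is not split, we have $\omega\in\ov{H_{\Gamma_2}}$. Projecting to the orthogonal summand $Y$ gives $\omega\in\ov{Y_-}$.

If $q$ is not identically zero on $\ov{Y_-}$, then Lemma \ref{lem:isotropic} lifts $k\omega$ to an isotropic line in $Y_-\otimes\OO$. This line is orthogonal to all invariant classes, and so it is admissible.

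We may therefore assume that $q$ vanishes on $\ov{Y_-}$. Then $Y_-(1/2)$ is a self-dual lattice, so its rank $r>0$ is even. Moreover, $Y_-=2Y_-^\vee=(1-g)Y$. Since $1-g\equiv1+g$ modulo $2$, we obtain
\[
 \omega\,\in\,\ov{Y_-}\,\subseteq\,\ov{Y_+}\,\subseteq\,\ov P .
\]
As $\omega$ also lies in $\ov{H_\Gamma}$, Lemma \ref{lem:dichotomy} gives $P=N^\Gamma\otimes W$.

Suppose that the bilinear form on $\ov{Y_+}$ is non-zero. Then $N^\Gamma/2N^\Gamma$ contains a non-degenerate plane. Such a plane contains a vector $\ov c$ with $q(\ov c)=1$. It is not in the radical, and $\ov c\in\ov c^\perp$ because $p=2$. So Lemma \ref{lem:invariant} applies.

We finish by showing that the bilinear form on $\ov{Y_+}$ cannot vanish. If it does, then $\ov{Y_+}\subseteq\ov{Y_+}{}^\perp=\ov{Y_-}$, and so $\ov{Y_+}=\ov{Y_-}$. Hence $Y_+(1/2)$ is a self-dual lattice as well, and $\rk Y=2r$ is a positive multiple of $4$. By Corollary \ref{cor:U}, we have $|\Delta|\leq2$, and $4$ divides $\rk H^{\Gamma'}$. Now $\Gamma'$ is a tame symplectic group of order $1$, $3$, $5$ or $7$, so this rank is $22$, $10$, $6$ or $4$. Thus $|\Gamma'|=7$, and $Y=H^{\Gamma'}$ has rank $4$.

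Let $S_+$ and $S_-$ be the eigenlattices of $g$ in $N^{\Gamma'}$. Since $\omega$ is orthogonal to both $\ov{Y_+}$ and $\ov{Y_-}$, Lemma \ref{lem:dichotomy} gives $Y_\pm=S_\pm\otimes W$. Hence
\[
 B\,:=\,(S_+\oplus S_-)(1/2)
\]
is an even lattice of signature $(1,3)$ that is self-dual at $2$. At odd primes, it agrees with $N^{\Gamma'}(1/2)$. The lattice $N_{\Gamma'}$ is self-dual at $2$, because $N_{\Gamma'}\otimes W=H_{\Gamma'}$ by Lemma \ref{lem:dichotomy}. So $B$ and $N_{\Gamma'}$ are self-dual at all primes other than $7$. As $2$ is a square in $\ZZ_7$, their discriminant forms at $7$ are opposite. They glue to an even unimodular lattice of signature $(1,21)$. This is impossible, because $1-21$ is not divisible by $8$.
\end{proof}

\subsection{The main theorem}

\begin{Theorem}
\label{thm:main}
Let $X$ be a K3 surface over an algebraically closed field of characteristic $p>0$, and let $\Gamma\subseteq\Aut(X)$ be finite and cyclic. Then $(X,\Gamma)$ has a projective lift over a finite extension of $W$.
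\end{Theorem}

\begin{proof}
By Theorem \ref{thm:criterion}, it suffices to find an admissible line.

Suppose first that $X$ has finite height. We choose the line as for the quasi-canonical lifts of Nygaard and Ogus \cite{NO}. By Section \ref{subsec:crystals} and \eqref{eq:Hprime}, we have $H_1\oplus H_{>1}\subseteq H'$. So $\omega\in\ov{H_{>1}}$ by \eqref{eq:cap}. The isocrystal $H_{>1}\otimes K$ is simple, so $\Gamma$ generates a subfield of its endomorphism algebra. Hence Lemma \ref{lem:eigen} applies to $H_{>1}$. The resulting line is admissible, because $H_{>1}$ is totally isotropic and orthogonal to all Chern classes.

Now let $X$ be supersingular. Admissibility depends only on the image of $\Gamma$ in $\mathrm{O}(N)$, so we may replace $\Gamma$ by this image. Let $\chi:\Gamma'\to W^\times$ lift the character by which $\Gamma'$ acts on $\omega$. Let $\Delta$ be the largest split subgroup of $\Gamma_p$. Note that a line on which $\Gamma$ acts by a character $\psi$ is orthogonal to all invariant classes if $\psi\neq1$, and is isotropic if $\psi^2\neq1$.

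Assume $\Delta=\Gamma_p$. Let $P_\chi$ be the $\chi$-eigenlattice of $H^{\Gamma_p}$. Its reduction contains $\omega$. If $\chi^2\neq1$, then every lift of $\omega$ to $P_\chi$ spans an admissible line. If $\chi^2=1$, then $P_\chi$ is an orthogonal summand of $H^{\Gamma_p}$. So $\omega$ is not in the radical of $\ov{P_\chi}$, and it has an isotropic lift to $P_\chi$ by Hensel's lemma. For $\chi\neq1$, this lift spans an admissible line. For $\chi=1$, the group $\Gamma$ is split, and Proposition \ref{prop:splitcase} applies.

Assume $\Delta\neq\Gamma_p$, and put $m=[\Gamma_p:\Delta]$. Let $\Delta^+\subseteq\Gamma_p$ contain $\Delta$ with index $p$, and let $U$ be as in Corollary \ref{cor:U}. As $\Delta^+$ is not split, we have $\omega\in\ov{H_{\Delta^+}}$. Projecting to $U$ gives $\omega\in\ov{U_{\Delta^+}}$. On $U_{\Delta^+}$, the group $\Delta$ acts trivially and $\Delta^+$ has no invariants. So all eigenvalues of a generator of $\Gamma_p$ have order $m$. By Lemma \ref{lem:eigen}, $k\omega$ lifts to a line on which $\Gamma$ acts by a character $\psi$, whose order is $m$ times the order of $\chi$. If $\psi^2\neq1$, then this line is admissible. Otherwise, $p=m=2$ and $\chi=1$, and Proposition \ref{prop:two} applies.
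\end{proof}

\begin{Corollary}
Let $g$ be an automorphism of finite order $n$ of a K3 surface over $k$. Then some complex projective K3 surface has an automorphism of order $n$ with the same characteristic polynomial on $H^2$. In particular, $|(\ZZ/n\ZZ)^\times|\leq20$ and $n\leq66$.
\end{Corollary}

\begin{proof}
The generic fiber of the lift, with its automorphism, descends to a finitely generated field. We embed this field into $\mathbb{C}$. The characteristic polynomials agree by smooth and proper base change. Over $\mathbb{C}$, the bounds on $n$ are due to Keum \cite{Keum}.
\end{proof}

\begin{Remark}
The admissible lines above are defined over $W[\zeta_m]$ or over an extension of $W$ of degree at most $2$. Proposition \ref{prop:constant} then extracts a $p$-power root of a uniformizer, whose degree we have not bounded. It would be interesting to know the least ramification over which a given automorphism lifts.
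\end{Remark}

\end{document}
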